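\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\be}{\mathbf e}
\newcommand{\co}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\tH}{\widetilde H}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\hotimes}{\widehat{\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GK}{GK}
\DeclareMathOperator{\Gal}{Gal}
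\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Unitary completions of Speh representations of $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\Q_p$. We show that every Speh representation of $\GL_n(F)$ with $p$-adically unitary central character has an admissible unitary Banach completion of the same Gelfand--Kirillov dimension as itself. It follows that, for every composite $n$, the group $\GL_n(F)$ has a supersingular representation whose dimension is smaller than that of the flag variety.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this note we construct $p$-adic Banach representations of $\GL_n(F)$ which play the role of the Speh representations. Most of this introduction treats $\GL_4(\Q_p)$, the first interesting case.

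Let $E$ be a large finite extension of $\Q_p$, and put $K_j:=1+p^jM_4(\Z_p)$. An admissible smooth representation $V$ of $\GL_4(\Q_p)$ has \emph{Gelfand--Kirillov dimension} $\GK(V)=d$ if $\dim V^{K_j}$ grows like $p^{jd}$. The dimension of an admissible unitary Banach representation over $E$ is that of its reduction.

In characteristic $0$, the generic irreducible smooth representations have dimension $6$, the dimension of the flag variety, and all supercuspidal representations are generic. Now let $\delta$ be a square integrable representation of $\GL_2(\Q_p)$ whose central character has finite order. The Speh representation $u(\delta,2)$ is the Langlands quotient of $\delta|\det|^{1/2}\times\delta|\det|^{-1/2}$. It has dimension $4$, so an admissible Banach representation containing it has dimension at least $4$. One cannot complete it by unitary parabolic induction, because the inducing representation has no invariant norm. This leads to the following questions (see \cite[\S 16]{Vi22} for background).

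\begin{question}\label{q}
(1) Does $u(\delta,2)$ have an admissible unitary completion of dimension $4$?

(2) Does every supersingular (that is, supercuspidal) irreducible admissible representation of $\GL_4(\Q_p)$ over $\overline{\mathbb F}_p$ have dimension at least $6$?
\end{question}

The difficulty is that a dense smooth subrepresentation gives no upper bound for the dimension of a Banach representation. The closest results we know of are the following, where we suppress some restrictions on $p$.

\begin{theorem}[\cite{DPS}, \cite{So}]
Let $\Pi$ be an admissible Banach representation whose locally analytic vectors have an infinitesimal character.

(1) $\GK(\Pi)$ is less than twice the dimension of the flag variety.

(2) For the group $\GL_2(F)$, one has $\GK(\Pi)\leq [F:\Q_p]$.
\end{theorem}

Zhao \cite{Zh} showed that (2) is an equality when $\Pi$ is infinite dimensional. For $\GL_4(\Q_p)$, part (1) gives the bound $11$. Our result for this group is the following.

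\begin{theorem}[cf.\ Thm.~\ref{main}, Cor.~\ref{ss}]\label{intro}
For every $p$, the representation $u(\delta,2)$ has an admissible unitary completion of dimension $4$, and $\GL_4(\Q_p)$ has a supersingular representation of dimension at most $4$.
\end{theorem}

In general, let $F/\Q_p$ be any finite extension, and let $n=am$ with $a,m\geq 2$. We complete each Speh representation $u(\delta,m)$ of $\GL_n(F)$ with $p$-adically unitary central character to an admissible unitary representation of dimension exactly
\[
[F:\Q_p]\,\frac{n(n-m)}{2}=\GK(u(\delta,m)),
\]
and we obtain supersingular representations of at most this dimension. The proof of Thm.~\ref{intro} has three steps.

\subsection*{Cohomology below the middle degree}
Up to twist, $u(\delta,2)$ occurs in $H^2$ of a compact unitary Shimura threefold, together with a $2$-dimensional Galois representation $\rho$ (cf.\ \cite{Cl93}, \cite{HT}). We show that these classes survive in the completed cohomology $\tH^2$. Our completion $\Pi$ is the closure of $u(\delta,2)$ in $\Hom_{\Gal}(\rho,\tH^2)$.

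\subsection*{Capelli relations}
Lan and Pan \cite{LP} combined the geometric Sen theory of Pan and Rodr\'iguez Camargo \cite{Pa22}, \cite{RC} with a vanishing theorem of Bhatt to restrict the infinitesimal characters below the middle degree. For Hilbert modular varieties, Pan \cite{Pa26} obtained annihilating ideals of the whole enveloping algebra, and indicated that the method should extend to other Shimura varieties. We use the same inputs, quoted in Thm.~\ref{geom}.

Let $\be=(e_{ij})$ be the matrix of standard generators of $\gl_4$, and let $\theta$ be the Sen operator, suitably normalized. A Koszul complex on $\bP^3$ shows that the $3\times 3$ Capelli minors of $\be+\theta$ kill the locally analytic vectors of $\tH^2$ (Prop.~\ref{capelli}). The main point is that, on $\rho\otimes\Pi$, the operator $\theta$ acts through $\rho$ alone. So $\Pi^{\an}$ satisfies one such system of relations for \emph{each} Hodge--Tate weight of $\rho$. Together the two systems force a quadratic equation on $\be$ (Thm.~\ref{global}).

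\subsection*{Pencils of nilpotent matrices}
It remains to deduce $\GK(\Pi)\leq 4$ from this equation. The variety $X^2=0$ has dimension $8$, so we must gain a factor $2$. As Sorgdrager \cite{So} does with the Casimir elements of $\GL_2$, we transport the equation to the graded Iwasawa algebra modulo $p$. We find that $(X+zX^{(p)})^2=0$, identically in $z$, on the characteristic variety of the reduction of $\Pi$. Here $X^{(p)}$ is obtained by raising the entries of $X$ to the $p$-th power. An isotropy argument, modelled on that for the global nilpotent cone \cite{Gi}, shows that this locus has dimension at most $4$ (Thm.~\ref{bound}).

\section{Locally analytic vectors and Gelfand--Kirillov dimension}
Let $F$ be a finite extension of $\Q_p$, with ring of integers $\co_F$, uniformizer $\varpi$, ramification index $e$, and residue field $k_F$ of cardinality $q$. Let $E\subset\overline{\Q}_p$ be a finite extension of $\Q_p$ containing the conjugates of $F$, with uniformizer $\varpi_E$ and residue field $k$. We normalize the valuation by $v(p)=1$. Let $\Sigma$ be the set of embeddings $F\to E$, and put $K_j:=1+p^jM_n(\co_F)$.

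For a non-zero admissible smooth representation $V$ of $\GL_n(F)$, we write $\GK(V)=d$ if $p^{-jd}\dim V^{K_j}$ stays between two positive constants for large $j$. In characteristic $p$ such a $d$ exists and is the dimension of the dual Iwasawa module (cf.\ \cite[Prop.~2.18]{EP}). It therefore does not increase on passing to subquotients. For an admissible unitary Banach representation $\Pi$ with unit ball $\Pi^0$, put $\GK(\Pi):=\GK(\Pi^0/\varpi_E)$. We denote by $\Pi^{\an}$ its locally $\Q_p$-analytic vectors.

We have $\gl_n(F)\otimes_{\Q_p}E=\prod_{\sigma\in\Sigma}\gl_n(E)$. Let $e^\sigma_{ij}$ be the matrix units of the factor $\sigma$. Then $\be^\sigma:=(e^\sigma_{ij})$ is an $n\times n$ matrix over the enveloping algebra. For an integer $a\geq 1$, put
\[
d_a:=\frac{n^2}{2}\Big(1-\frac1a\Big).
\]
The aim of this section is the following bound.

\begin{theorem}\label{bound}
Let $\Pi\neq 0$ be an admissible unitary Banach representation of $\GL_n(F)$ over $E$. Suppose that for each $\sigma\in\Sigma$ there is a monic $f_\sigma\in E[u]$ of degree $a$ such that the entries of $f_\sigma(\be^\sigma)$, or those of $f_\sigma({}^t\be^\sigma)$, kill $\Pi^{\an}$. Then $\GK(\Pi)\leq [F:\Q_p]\,d_a$.
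\end{theorem}

\subsection{Valuations on the Iwasawa algebra}
Choose a strictly convex increasing sequence of integers $2\leq w_0<w_1<\cdots$ with $w_{l+e}=pw_l$. To get one, approximate the first $e$ terms of the sequence $p^{l/e}$ by rational numbers and rescale. Fix an integer $c>2w_e$, and put $\cL:=p^cM_n(\co_F)$ and $K:=K_c=\exp\cL$. Let $(\zeta_s)$ be a $\Z_p$-basis of $W(k_F)$. The matrices $p^c\varpi^r\zeta_se_{ij}$, with $0\leq r<e$, form a $\Z_p$-basis of $\cL$. We give such a matrix the weight $w_r$.

For $x\in p^i\cL$ and $y\in p^j\cL$, both $\log(\exp x\exp y)-x-y$ and the logarithm of the commutator of $\exp x$ and $\exp y$ lie in $p^{i+j+c-1}\cL$. Hence these weights define a $p$-valuation on $K$, for which the exponentials of the basis vectors form an ordered basis. Put $b_{ijrs}:=\exp(p^c\varpi^r\zeta_se_{ij})-1$. The elements of $\Lambda:=\co_E[[K]]$ are the series $\sum c_\alpha b^\alpha$ in ordered monomials. Let $w(\alpha)$ be the total weight of $b^\alpha$. For rational $0<t<1$, put
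\[
v_t\Big(\sum c_\alpha b^\alpha\Big):=\min_\alpha\big(v(c_\alpha)+t\,w(\alpha)\big).
\]
By \cite[Prop.~4.2]{ST}, $v_t(xy)\geq v_t(x)+v_t(y)$. The completion $D_t$ of $\Lambda[1/p]$ for $v_t$ contains the distribution algebra $D(K)$.

Commutators $g$ of elements of $K$ lie in $K_{2c}$, so they satisfy $v_t(g-1)\geq\min(1,tp^c)$. For small $t$ this exceeds $2tw_e$. The symbols $X_{ijrs}$ of the $b_{ijrs}$ then commute, and
\[
\gr D_t=(\gr E)[X_{ijrs}],\qquad \gr E=k[\epsilon^{\pm1}].
\]
Likewise $k[[K]]$ is filtered by the lowest weight of a monomial, which we denote by $\ord$, and its graded ring is $k[X]:=k[X_{ijrs}]$. This filtration is linearly equivalent to the filtration by powers of the maximal ideal. So for a left ideal $\bar J$, the dimension of $k[[K]]/\bar J$ is the Krull dimension of $k[X]/\gr\bar J$.

\begin{lemma}\label{symbol}
Let $J\subset\Lambda$ be a left ideal such that $\Lambda/J$ has no $p$-torsion, and let $\bar J$ be its image in $k[[K]]$. For all small $t$, the symbols of the elements of $D_tJ$ lie in the ideal of $\gr D_t$ generated by $\gr\bar J$.
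\end{lemma}

\begin{proof}
Choose finitely many $f_i\in J$ such that the symbols of the $\bar f_i\neq 0$ generate $\gr\bar J$. Take $t$ with $t\ord\bar f_i<v(\varpi_E)$ for all $i$. Then $f_i$ and $\bar f_i$ have the same symbol.

By density, it is enough to treat $f\in J$. Write $\bar f=\sum\bar a_i\bar f_i$ with $\ord\bar a_i+\ord\bar f_i\geq\ord\bar f$. Lift $\bar a_i$ to a series $a_i$ involving the same monomials. Then $v_t(a_if_i)\geq t\ord\bar f\geq v_t(f)$. Moreover $f-\sum a_if_i=\varpi_Ef'$, where $f'\in J$ and $v_t(\varpi_Ef')\geq v_t(f)$. Iterating gives $f=\sum a_i'f_i$ with $v_t(a_i'f_i)\geq v_t(f)$, which proves the lemma.
\end{proof}

Let $(\zeta_s^*)$ be the basis of $W(k_F)$ dual to $(\zeta_s)$ for the trace, and let $X_{rs}$ be the matrix $(X_{ijrs})_{i,j}$. For a matrix $A$, denote by $A^{(p)}$ the matrix of $p$-th powers of its entries. For an embedding $\tau:k_F\to k$, put
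\[
A_{r,\tau}:=\sum_s\tau(\zeta_s^*)X_{rs}\quad(0\leq r<e),\qquad
A_{e,\tau}:=\sum_s\tau(\zeta_s^*)X_{0s}^{(p)}=A_{0,\tau^{1/p}}^{(p)}.
\]
The entries of the $A_{r,\tau}$ with $r<e$ generate the $k$-algebra $k[X]$.

\begin{proposition}\label{pencil}
Let $J$ be as in Lem.~\ref{symbol}. Suppose that, for all $\sigma,i,j$, the ideal $D(K)J$ contains an element of the enveloping algebra which equals $((\be^\sigma)^a)_{ij}$ up to terms of degree less than $a$. Let $L$ be the residue field of a prime of $k[X]$ containing $\gr\bar J$. Then, for all $\tau$ and $0\leq r<e$,
\[
(A_{r,\tau}+zA_{r+1,\tau})^a=0\quad\text{in }M_n(L[z]).
\]
\end{proposition}

\begin{proof}
By Euler's formula for the Eisenstein polynomial of $\varpi$, the basis of $F$ dual to $(p^c\varpi^r\zeta_s)$ has the form $y_{rs}=\gamma\varpi^{-r}(\zeta_s^*+O(\varpi))$, with $\gamma\in F^\times$. In $D(K)$ we have
\[
e_{ij}^\sigma=\sum_{r,s}\sigma(y_{rs})\log(1+b_{ijrs}).
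\]
Among the terms $\pm\sigma(y_{rs})b_{ijrs}^N/N$ with $v(N)=\nu$, only that with $N=p^\nu$ has the least valuation. This valuation is $v(\gamma)+tw_l-l/e$, where $l=r+e\nu$.

Fix $r$ and $\tau$. Take $\nu$ large, and choose $\sigma$ inducing $\tau^{p^\nu}$ on $k_F$. Put
\[
l:=r+e\nu,\qquad t:=\frac{1}{e(w_{l+1}-w_l)}.
\]
By strict convexity, the minimum of $l'\mapsto tw_{l'}-l'/e$ is attained exactly at $l$ and $l+1$. So the matrix of symbols of $\be^\sigma$ is
\[
Y=\alpha A_{r,\tau}^{(p^\nu)}+\beta A_{r+1,\tau}^{(p^\nu)},
\]
where $\alpha,\beta\in\gr E$ are monomials of different degrees.

All the generators $e_{ij}^{\sigma'}$, $\sigma'\in\Sigma$, have the same valuation $v_t$. As $\nu\to\infty$, we have $t\to0$ and this valuation tends to $-\infty$. For large $\nu$, the terms of degree less than $a$ in the given elements are therefore negligible. By Lem.~\ref{symbol}, $Y^a$ vanishes in $M_n(L[\epsilon^{\pm1}])$. The proposition follows, since $\beta/\alpha$ is transcendental over $L$ and Frobenius is injective on $L$.
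\end{proof}

\subsection{Nilpotent pencils}
For a nilpotent matrix $A$, let $o(A)$ be half the dimension of its conjugacy class. It depends only on the Jordan type of $A$. Derivations are applied to matrices entrywise.

\begin{proposition}\label{isotropy}
Let $L$ be a finitely generated field over $k$, and let $A,B\in M_n(L)$ satisfy $(A+zB)^a=0$. Then
\[
\dim_L\{\partial A\ |\ \partial\in\Der_k(L),\ \partial B=0\}\leq d_a+o(A)-o(B).
\]
\end{proposition}

We first attach a differential form to a nilpotent matrix $N$ over a field $L'$. Let $d$ be the differential relative to some subfield. Choose $g\in\GL_n(L')$ such that $g^{-1}Ng$ is strictly upper triangular, and put
\[
\lambda(N):=\tr(N\,dg\,g^{-1}).
\]

\begin{lemma}\label{liouville}
(1) $\lambda(N)$ does not depend on $g$, and $\lambda(xN)=x\lambda(N)$ for $x\in L'$.

(2) If $d\lambda(N)=0$, then the matrices $\partial N$, for $\partial$ a derivation over the subfield, span a space of dimension at most $o(N)$.
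\end{lemma}

\begin{proof}
Replacing $g$ by $gb$, with $b$ upper triangular, adds $\tr(g^{-1}Ng\,db\,b^{-1})=0$. By the Bruhat decomposition, any two choices of $g$ differ, after such replacements, by a permutation matrix on the right. This does not change $dg\,g^{-1}$, and (1) follows.

For (2), take $g$ such that $g^{-1}Ng$ is in Jordan form, and put $Y_\partial:=(\partial g)g^{-1}$. Then
\[
\partial N=[Y_\partial,N],\qquad d\lambda(N)(\partial,\partial')=-\tr(N[Y_\partial,Y_{\partial'}]).
\]
The form $([Y,N],[Y',N])\mapsto\tr(N[Y,Y'])$ is non-degenerate and alternating on $[M_n(L'),N]$, a space of dimension $2o(N)$. The $\partial N$ span an isotropic subspace.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{isotropy}]
Put $y:=z^{-1}$. The kernels of the powers of $B+yA$ on $L[y]^n$ are direct summands. They form a flag with graded pieces of ranks $n_1,\dots,n_a\geq0$. Choose $g(y)\in\GL_n(L[y])$ carrying the standard flag of this type to it. Then $g(y)^{-1}(B+yA)g(y)$ is strictly upper triangular.

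The variety $\cP$ of flags of this type has dimension $\frac12(n^2-\sum n_i^2)\leq d_a$. Setting $y=0$ gives an $L$-point $V_\bullet$ of the subvariety $\cP_B$ defined by $BV_i\subset V_{i-1}$. By Spaltenstein \cite{Sp},
\[
\dim\cP_B\leq\dim\cP-o(B)\leq d_a-o(B).
\]
Let $k(B)\subset L$ be the field generated by the entries of $B$. Write $B=hB_0h^{-1}$, with $B_0$ in Jordan form and $h\in\GL_n(k(B))$. Then $h^{-1}V_\bullet$ is a point of the $k$-variety $\cP_{B_0}$. Let $\kappa\subset L$ be its residue field, and put $L_0:=k(B)\kappa$. Since $k$ is perfect, $\dim_\kappa\Omega_{\kappa/k}\leq d_a-o(B)$. Hence $\Der_{L_0}(L)$ has codimension at most $d_a-o(B)$ in the space of derivations killing $B$. By Lem.~\ref{liouville}~(2), it remains to show that $d\lambda(A)=0$ in $\Omega^2:=\Omega^2_{L/L_0}$.

We take differentials on $L(z)$ relative to $L_0(z)$. The flag $V_\bullet$ is defined over $L_0$. After multiplying $g(y)$ on the right by an $L$-point of the standard parabolic subgroup, we can thus assume $g(0)\in\GL_n(L_0)$. Write $g(y)=(1+yY+\cdots)g(0)$. Since $dB=0$,
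\[
\lambda(B+yA)=y\,d\tr(BY)+O(y^2).
\]
Thus $d\lambda(B+yA)\in y^2\Omega^2[y]$, and so
\[
d\lambda(A+zB)=z\,d\lambda(B+yA)\in z^{-1}\Omega^2[z^{-1}].
\]
On the other hand, $A+zB$ is triangularized in the same way by an element of $\GL_n(L[z])$. So $d\lambda(A+zB)$ lies in $\Omega^2[z]$ and has constant term $d\lambda(A)$. Comparing the two expressions gives $d\lambda(A)=0$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{bound}]
The $\Lambda$-module $N:=\Hom_{\co_E}(\Pi^0,\co_E)$ is finitely generated and has no $p$-torsion, and $\GK(\Pi)$ is the dimension of $N/\varpi_E$. Since $N$ is a finite sum of cyclic submodules $\Lambda/J$, it suffices to bound the Krull dimension of $k[X]/\gr\bar J$ for each of them.

By \cite[Thm.~5.2, Thm.~7.1]{ST}, $D(K)/D(K)J$ embeds in $D(K)\otimes_\Lambda N=(\Pi^{\an})'$. Up to sign and lower order terms, the antipode and transposition both preserve the set of entries of $(\be^\sigma)^a$. So $J$ satisfies the hypothesis of Prop.~\ref{pencil}.

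Let $L$ be the residue field of a minimal prime over $\gr\bar J$. Its transcendence degree is $\dim_L\Der_k(L)$. For $0\leq r\leq e$, let $T_r$ be the space of derivations killing all $A_{r',\tau}$ with $r\leq r'\leq e$. Then $T_0=0$. Also $T_e=\Der_k(L)$, because the entries of $A_{e,\tau}$ are $p$-th powers. By Prop.~\ref{pencil} and Prop.~\ref{isotropy},
\[
\dim_L T_{r+1}/T_r\leq\sum_\tau\big(d_a+o(A_{r,\tau})-o(A_{r+1,\tau})\big).
\]
Frobenius preserves Jordan types, so $\sum_\tau o(A_{e,\tau})=\sum_\tau o(A_{0,\tau})$. Summing over $r$ gives $\dim_L\Der_k(L)\leq[F:\Q_p]\,d_a$.
\end{proof}

\section{Completed cohomology and Capelli relations}
From now on $n=am$ with $a,m\geq2$. Note that $d_a=n(n-m)/2$.

\subsection{Notation and preliminaries}\label{setup}
Let $M^+$ be a totally real field of degree divisible by $4$ which has $F$ as a completion. Let $M$ be its compositum with an imaginary quadratic field $M_0$ in which $p$ splits. Fix a place $w$ of $M$ with $M_w=F$, and a place $x$ above another prime split in $M_0$.

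We use the unitary similitude group $\bG$ over $\Q$ of \cite[\S I.7]{HT}, attached to a central division algebra of degree $n$ over $M$ which is a division algebra at $x$ and $\bar x$ and is split elsewhere. It has signature $(1,n-1)$ at one real place and $(0,n)$ at the others. The parity condition of \emph{loc.\ cit.}\ holds because $[M^+:\Q]$ is even. We have $\bG(\Q_p)=\GL_n(F)\times G'$, where $G'$ collects the similitude factor and the other places above $p$.

The Shimura varieties $S_U$ of $\bG$ are smooth and projective of dimension $n-1$ over $M$. For a small tame level $U^p$, put
\[
H^i:=\varinjlim_{U_p}H^i(S_{U^pU_p,\overline M},E),\qquad
\tH^i:=\Big(\varprojlim_s\varinjlim_{U_p}H^i(S_{U^pU_p,\overline M},\Z/p^s)\Big)\otimes_{\Z_p}E.
\]
By \cite[\S 2]{Em}, $\tH^i$ is an admissible unitary Banach representation of $\bG(\Q_p)$, with a commuting continuous action of $\Gal_M$. There is an equivariant spectral sequence
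\begin{equation}\label{emerton}
H^s\big(\Lie\bG,(\tH^t)^{\an}\big)\Longrightarrow H^{s+t},
\end{equation}
whose terms are admissible smooth representations and whose edge map is the natural map $H^i\to\tH^i$.

Let $C$ be the completion of $\overline{\Q}_p$. For large $h$, let $\tH^i_h$ be the Banach space of vectors analytic on the $h$-th principal congruence subgroup $G_h$ of $\bG(\Q_p)$. Put
\[
V^i:=\varinjlim_h\tH_h^i\hotimes_EC=(\tH^i\hotimes_EC)^{\an}.
\]

Fix $\sigma\in\Sigma$. Through $\sigma$ we regard the $S_U$ as varieties over $E$, so that $\Gal_E$ acts semilinearly on $V^i$. The Hodge cocharacter $\mu$ is non-central only in the factor $\GL_n$ of $\bG_C$ indexed by $\sigma$. We get the Hodge--Tate period map $\pi_{\rm HT}:\mathcal S\to\bP^{n-1}_C$, where $\mathcal S$ is the Shimura variety over $C$ of infinite level at $p$. Let $\cF$ be the sheaf of locally analytic functions on $\mathcal S$, and let $\cF(l)$ be its twist by the pull-back of $\co(l)$. Let $\mathfrak n^0$ be the bundle on $\bP^{n-1}$ of nilpotent radicals of the Lie algebras of the stabilizers.

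\begin{theorem}[Rodr\'iguez Camargo; Bhatt, Lan--Pan]\label{geom}
(1) There is an equivariant isomorphism $H^i(\mathcal S,\cF)\cong V^i$.

(2) The bundle $\mathfrak n^0$ acts by zero on $\cF$. So the derivative of $\mu$ defines an endomorphism $\theta_\mu$ of $\cF$.

(3) The continuous operator $\Theta:=-\theta_\mu$ is the Sen operator of $V^i$. In particular, let $y\in\tH_h^i\hotimes_EC$, and suppose that $g\mapsto gy$ is an analytic function of $\log\cyc(g)$ on an open subgroup of $\Gal_E$. Then $\Theta y$ is the derivative of this function at $0$.

(4) $H^i(\mathcal S,\cF(-l))=0$ for $i<n-1$ and $l\geq1$.
\end{theorem}

Parts (1)--(3) are the main theorems of \cite{RC} (cf.\ \S 1.1 there). Part (4) is \cite[Thm.~4.3.4]{LP}. It applies because $\co(n)$ corresponds, up to torsion, to the canonical bundle of $S_U$, so that the automorphic line bundle corresponding to $\co(1)$ is ample.

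Write $e_{ij}$ for $e^\sigma_{ij}$ and $\be$ for $(e_{ij})$. After replacing $e_{ij}$ by $-e_{ji}$ if necessary, there are homogeneous coordinates $x_1,\dots,x_n$ on $\bP^{n-1}$ with $e_{ij}x_l=-\delta_{il}x_j$. Where $x_j\neq0$, the matrix $\sum_i(x_i/x_j)e_{ij}$ is a projector onto the tautological line. Two such projectors differ by a section of $\mathfrak n^0$. By (2), there is therefore an endomorphism $\theta$ of $\cF$ with
\begin{equation}\label{theta}
\sum_ix_ie_{ij}f=-x_j\theta f\qquad(1\leq j\leq n).
\end{equation}
It is $\co_{\bP^{n-1}}$-linear and commutes with $\Lie\bG$. Up to sign and a central element, the derivative of $\mu$ is such a projector. Hence
\begin{equation}\label{sen}
\Theta=\pm\theta+\mathfrak z,\qquad\text{with $\mathfrak z$ in the center of $\Lie\bG_C$}.
\end{equation}

\subsection{Capelli relations}
We recall the exterior algebra description of the Capelli minors (cf.\ \cite{IU}). Let $\bigwedge$ be the exterior algebra on $\xi_1,\dots,\xi_n$. In $\bigwedge\otimes\,\mathrm U(\gl_n)[u]$, put
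\[
\eta_j(u):=\sum_i\xi_i(e_{ij}+u\delta_{ij}),\qquad
D_{j_1,\dots,j_r}(u):=\eta_{j_r}(u+r-1)\cdots\eta_{j_2}(u+1)\,\eta_{j_1}(u).
\]
The commutation relations of $\gl_n$ give $\eta_i(u+1)\eta_j(u)+\eta_j(u+1)\eta_i(u)=0$. So $D_{j_1,\dots,j_r}(u)$ is alternating in its indices. Put $\omega:=\xi_n\cdots\xi_1$. Then $D_{1,\dots,n}(u)=\omega\,c(u)$, where the Capelli determinant $c(u)$ is monic of degree $n$ and has central coefficients. On the trivial module it acts by $u(u+1)\cdots(u+n-1)$.

Let $V$ be a $\gl_n$-module and $h$ an endomorphism of this module, for example a scalar. We say that $V$ satisfies $R(r,h)$ if the coefficients of all the $D_{j_1,\dots,j_r}(h)$, in the standard basis of $\bigwedge^r$, kill $V$.

\begin{proposition}\label{capelli}
For $0\leq i\leq n-1$, the module $V^i$ satisfies $R(i+1,\theta)$.
\end{proposition}

\begin{proof}
Let $\partial_l$ be the contraction dual to $\xi_l$, and let $\iota:=\sum x_l\partial_l$ be the Koszul differential. Put
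\[
\cZ^r:=\ker\big(\iota:\textstyle\bigwedge^r\otimes\cF\to\bigwedge^{r-1}\otimes\cF(1)\big),
\]
so that $\cZ^0=\cF$. The Koszul complex on $\bP^{n-1}$ is locally split exact. We thus have a resolution
\[
0\to\textstyle\bigwedge^n\otimes\cF(r-n)\to\cdots\to\bigwedge^{r+1}\otimes\cF(-1)\to\cZ^r\to0
\]
by $n-r$ terms, all with negative twist. By Thm.~\ref{geom}~(4), $H^i(\mathcal S,\cZ^r)=0$ whenever $i+(n-r-1)<n-1$, that is, whenever $i<r$.

Let $\phi$ be a local section of $\cZ^r$, and let $\gl_n$ act on the second factor only. Applying $e_{lj}$ to the equation $\iota\phi=0$ gives $\iota(e_{lj}\phi)=x_j\partial_l\phi$. For $u\in\theta+\Z$, equation (\ref{theta}) now gives
\[
\iota\big(\eta_j(u)\phi\big)=\sum_lx_l(e_{lj}+u\delta_{lj})\phi-x_j\sum_l\xi_l\partial_l\phi=x_j(u-\theta-r)\phi.
\]
So $\eta_j(\theta+r)$ maps $\cZ^r$ to $\cZ^{r+1}$. Consequently the map of sheaves $D_{j_1,\dots,j_r}(\theta):\cF\to\bigwedge^r\otimes\cF$ factors through $\cZ^r$. For $r=i+1$, it therefore induces zero on $H^i$.
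\end{proof}

The next lemma is a special case of the theory of quantized elementary divisors of Oshima \cite{Os}. We give a direct proof.

\begin{lemma}\label{minpoly}
(1) $R(r,h)$ implies $R(r',h-l)$ for $r\leq r'\leq n$ and $0\leq l\leq r'-r$.

(2) Let $h_1,\dots,h_a$ be integers in arithmetic progression with difference $\pm m$. If $V$ satisfies $R(n-m+1,h_\nu)$ for every $\nu$, then the entries of $\prod_\nu(\be+h_\nu)$ kill $V$.
\end{lemma}

\begin{proof}
A product $D_{j_1,\dots,j_{r'}}(h-l)$ contains $r$ consecutive factors with arguments $h+r-1,\dots,h$. This proves (1).

Since the products $D$ are alternating, we can choose for each $i$ an element $P_i(u)=\pm D_{1,\dots,\widehat i,\dots,n}(u+1)$ with $P_i(u)\eta_j(u)=\delta_{ij}\,\omega\,c(u)$. Define a matrix $Q(u)$ by $P_i(u)\xi_j=\omega\,Q_{ij}(u)$. Then
\[
Q(u)(\be+u)=c(u)\cdot 1_n.
\]
We now work modulo the annihilator of $V$. By (1), $c(u)$ vanishes at the $n$ distinct integers $h_\nu-l$ with $0\leq l\leq m-1$, and $Q(u)$ vanishes at those with $l\geq1$. Cancelling the common linear factors gives
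\[
Q'(u)(\be+u)=\prod_\nu(u-h_\nu)\cdot1_n
\]
for some matrix polynomial $Q'$. Substituting $u=-\be$ on the right proves (2).
\end{proof}

\subsection{Galois isotypic subspaces}
The main result of this section is the following.

\begin{theorem}\label{global}
Let $\rho$ be an absolutely irreducible $a$-dimensional representation of $\Gal_M$ over $E$. Suppose that it is Hodge--Tate at $w$, and that its weights at each $\sigma\in\Sigma$ form an arithmetic progression with difference $m$.

(1) The map $\Hom_{\Gal_M}(\rho,H^{n-m})\to\Hom_{\Gal_M}(\rho,\tH^{n-m})$ is injective.

(2) Let $W$ be the space of locally analytic vectors of $\Hom_{\Gal_M}(\rho,\tH^{n-m})$ killed by the center of $\Lie\bG$. For each $\sigma$, there is a monic $f_\sigma\in\Z[u]$ of degree $a$ such that the entries of $f_\sigma(\be^\sigma)$, or those of $f_\sigma({}^t\be^\sigma)$, kill $W$.
\end{theorem}

For (1) we need to control the terms of (\ref{emerton}).

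\begin{lemma}\label{weights}
Let $t\leq n-1$. Then $H^s(\Lie\bG,(\tH^t)^{\an})$ is a union of finite dimensional continuous representations of $\Gal_M$. Their Sen weights at $\sigma$ are integers, any two of which differ by at most $t$.
\end{lemma}

\begin{proof}
We first check, as in \cite{Pa22}, that the action $\psi:\Gal_E\to\End(\tH_h^t)$ is continuous for the operator norm. Let $\tH^{t,0}$ be the unit ball of $\tH^t$, and let $\mathcal A^0$ be the unit ball of the space of analytic functions on $G_h$. The unit ball of $\tH_h^t$ is $(\tH^{t,0}\hotimes\mathcal A^0)^{G_h}$. The group $G_{h+N}$ acts trivially on $\mathcal A^0/p^N$. So the reduction of this ball modulo $p^N$ embeds in $(\tH^{t,0}/p^N)^{G_{h+N}}\otimes\mathcal A^0/p^N$. The first factor is finite, hence fixed by an open subgroup of $\Gal_E$. This proves the continuity.

Let $\mathcal B$ be the closed $E$-subalgebra of $\End(\tH_h^t)$ generated by $\psi(\Gal_E)$. By Sen's theorem for Banach algebras \cite{Se}, there are a unit $\beta$ and an element $\varphi$ of $\mathcal B\hotimes_EC$ such that
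\[
\beta^{-1}\psi(g)\,g(\beta)=\exp\big(\varphi\log\cyc(g)\big)
\]
for $g$ in an open subgroup. Applying Thm.~\ref{geom}~(3) to the vectors $\beta y$, with $y\in\tH_h^t$, shows that $\Theta=\beta\varphi\beta^{-1}$ on $\tH_h^t\hotimes_EC$. By the same formula, $\beta\varphi\beta^{-1}$ gives the Sen operator of any finite dimensional continuous $\mathcal B$-module.

Let $Z_h$ be the Banach space of $s$-cocycles of $\Lie\bG$ with values in $\tH_h^t$, and let $N_h$ be its image in $H^s(\Lie\bG,(\tH^t)^{\an})$. The $N_h$ exhaust the latter space, which has countable dimension. The kernel of $Z_h\to N_h$ is a countable increasing union of continuous images of Banach spaces. By the Baire and open mapping theorems, it is closed and of finite codimension. So $N_h$ is a finite dimensional continuous $\mathcal B$-module, and $\Theta$ induces its Sen operator.

By Prop.~\ref{capelli} and Lem.~\ref{minpoly}~(1), $c(\theta-l)$ kills $V^t$ for $0\leq l\leq n-1-t$. It therefore kills $Z_h\hotimes_EC$ and $N_h\otimes_EC$. The center of the enveloping algebra acts on Lie algebra cohomology as it does on the trivial module. So on $N_h\otimes_EC$ we have $\Theta=\pm\theta$ by (\ref{sen}), and $c(u)=u(u+1)\cdots(u+n-1)$. Taking $l=0$ and $l=n-1-t$ shows that the eigenvalues of $\theta$ are integers in $[-t,0]$.
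\end{proof}

\begin{proof}[Proof of Thm.~\ref{global}]
(1) By (\ref{emerton}), the kernel of $H^{n-m}\to\tH^{n-m}$ is filtered by subquotients of the groups $H^s(\Lie\bG,(\tH^t)^{\an})$ with $t<n-m$. The extreme weights of $\rho$ at $\sigma$ differ by $(a-1)m=n-m$. By Lem.~\ref{weights}, $\rho$ is not a subquotient of this kernel.

(2) Since $\rho$ is absolutely irreducible, the evaluation map $\rho\otimes_EW\to(\tH^{n-m})^{\an}$ is injective. Fix $\sigma$. For each weight $\kappa$ of $\rho$ at $\sigma$, choose a non-zero $y\in\rho\otimes_EC$ on which $\Gal_E$ acts by $\cyc^\kappa$. Then $y\otimes W$ spans a submodule of $V^{n-m}$ isomorphic to $W\otimes_EC$. By Thm.~\ref{geom}~(3) and (\ref{sen}), $\theta$ acts on it by the scalar $\pm\kappa$, with a sign independent of $\kappa$. By Prop.~\ref{capelli}, $W$ satisfies $R(n-m+1,\pm\kappa)$. This holds for all $a$ weights, so Lem.~\ref{minpoly}~(2) applies.
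\end{proof}

\section{Speh representations and their reductions}
We fix an isomorphism $\overline{\Q}_p\cong\mathbb C$ for the coefficients of smooth representations. Let $\delta$ be an essentially square integrable irreducible representation of $\GL_a(F)$. The Speh representation $u(\delta,m)$ is the Langlands quotient of
\[
\delta|\det|^{\frac{m-1}2}\times\delta|\det|^{\frac{m-3}2}\times\cdots\times\delta|\det|^{\frac{1-m}2}.
\]
The largest nilpotent orbit in its local character expansion has $m$ Jordan blocks of size $a$ (\cite[\S II.2]{MW}). This orbit has dimension $n(n-m)$ over $F$, so
\begin{equation}\label{smooth}
\GK(u(\delta,m))=[F:\Q_p]\,\frac{n(n-m)}2.
\end{equation}

\begin{theorem}\label{main}
Suppose that the central character of $u(\delta,m)$ takes values in $\overline{\Z}_p^\times$. Then, for $E$ large enough, $u(\delta,m)$ is a dense subrepresentation of an admissible unitary Banach representation $\Pi$ of $\GL_n(F)$ over $E$ with
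\[
\GK(\Pi)=[F:\Q_p]\,\frac{n(n-m)}2.
\]
\end{theorem}

We need to realize $u(\delta,m)$ in cohomology. The following proposition assembles known results; classes of this kind were studied by Clozel \cite{Cl93}.

\begin{proposition}\label{globalize}
There are an unramified character $\chi$ of $F^\times$, a tame level $U^p$, and a representation $\rho$ as in Thm.~\ref{global}, such that $u(\delta,m)\otimes\chi\circ\det$ embeds $\GL_n(F)$-equivariantly in $\Hom_{\Gal_M}(\rho,H^{n-m})$. Its image is fixed by an open subgroup of $G'$.
\end{proposition}

\begin{proof}
After an unramified twist, we can assume that $\delta$ is unitary in the complex sense. We first construct a conjugate self-dual cuspidal representation $\pi_0$ of $\GL_a(\bA_M)$ such that
\begin{itemize}
\item $\pi_{0,w}$ is an unramified twist of $\delta$, and $\pi_{0,x}$ is supercuspidal;
\item at each infinite place, $\pi_0$ has parameter $\bigoplus_{j=1}^a(z/\bar z)^{m(a+1-2j)/2}$.
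\end{itemize}
Let $\eta$ be a conjugate self-dual Hecke character of $M$ with infinite components $(z/\bar z)^{(a-1)(m-1)/2}$. The infinite components required of $\pi_1:=\pi_0\otimes\eta$ are regular algebraic. Take a definite unitary group in $a$ variables for $M/M^+$, quasi-split at all finite places. By the limit multiplicity theorems of \cite{Cl86} and \cite[\S 5]{Sh}, it has an automorphic representation with any prescribed weight, and with prescribed square integrable components, up to unramified twist, at the split places below $w$ and $x$. Its base change \cite[Cor.~5.3]{La} is supercuspidal at $x$, hence cuspidal. This gives $\pi_1$, and so $\pi_0$.

By \cite[Thm.~VII.1.9]{HT}, $\pi_1$ has an associated Galois representation $\rho_1$. It is absolutely irreducible, because $\pi_{1,x}$ is supercuspidal. Its Hodge--Tate weights at each embedding form a progression with difference $m$.

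Let $u(\pi_0,m)$ be the residual representation of $\GL_n(\bA_M)$ attached to $\pi_0$. It is conjugate self-dual and has cohomology with trivial coefficients. Since $\pi_{0,x}$ is supercuspidal, it transfers to the division algebra of \S\ref{setup} (\cite[Thm.~VI.1.1]{HT}). By Clozel's descent theorem \cite[Thm.~VI.2.9, Lem.~VI.2.10]{HT}, the transfer, paired with a suitable finite order Hecke character of $M_0$, is the base change of an automorphic representation $\pi$ of $\bG(\bA)$. The same theorem gives $\sum(-1)^i\dim R^i\neq0$, where
\[
R^i:=\Hom_{\bG(\bA^\infty)}\Big(\pi^\infty,\varinjlim_UH^i(S_{U,\overline M},\overline{\Q}_p)\Big).
\]
The component of $\pi$ at $\GL_n(F)$ is $u(\pi_{0,w},m)$.

Kottwitz's theorem \cite[Thm.~1]{Ko} computes the traces of almost all Frobenius elements on $\sum(-1)^i[R^i]$ from the Satake parameters of $\pi$. With Chebotarev's theorem, it shows that this virtual representation is a non-zero multiple of
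\[
[\rho]+[\rho(-1)]+\cdots+[\rho(1-m)].
\]
Here $\rho$ is a twist of $\rho_1$ or $\rho_1^\vee$ by a Hodge--Tate character, and the average Frobenius weight of the sum is $n-1$. By Deligne's theorem, $R^i$ is pure of weight $i$, so there is no cancellation between degrees. Hence $\rho$ is pure of weight $n-m$, the space $R^{n-m}$ is non-zero, and all its constituents are isomorphic to $\rho$. In particular $\rho\subset R^{n-m}$. To conclude, fix a non-zero vector in the remaining components of $\pi^\infty$, choose $U^p$ fixing it, and enlarge $E$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
Let $\pi:=u(\delta,m)\otimes\chi\circ\det$ be as in Prop.~\ref{globalize}. By Thm.~\ref{global}~(1), $\pi$ embeds in the admissible unitary representation $\Hom_{\Gal_M}(\rho,\tH^{n-m})$ of $\bG(\Q_p)$. Let $\Pi$ be its closure. An open subgroup of $G'$ acts trivially on $\Pi$, so $\Pi$ is admissible for $\GL_n(F)$.

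The center of $\GL_n(F)$ acts on $\Pi$ by a smooth character. So the center of $\Lie\bG$ kills $\Pi^{\an}$, and $\Pi^{\an}\subset W$. By Thm.~\ref{global}~(2) and Thm.~\ref{bound}, $\GK(\Pi)\leq[F:\Q_p]\,d_a$. Conversely,
\[
\dim_E\pi^{K_j}\leq\dim_E\Pi^{K_j}\leq\dim_k(\Pi^0/\varpi_E)^{K_j},
\]
so (\ref{smooth}) gives equality.

Finally, the central characters of $\pi$ and $u(\delta,m)$ are both $p$-adically unitary, hence so is $\chi$. Twisting $\Pi$ by $\chi^{-1}\circ\det$ gives the required completion.
\end{proof}

To pass to characteristic $p$, we detect supersingularity on Iwahori fixed vectors, as is done in \cite{HKV}.

\begin{corollary}\label{ss}
The group $\GL_n(F)$ has an irreducible admissible supersingular representation $V$ over $\overline{\mathbb F}_p$ with
\[
\GK(V)\leq[F:\Q_p]\,\frac{n(n-m)}2<[F:\Q_p]\,\frac{n(n-1)}2.
\]
\end{corollary}

\begin{proof}
Apply Thm.~\ref{main} to $\pi:=u(\mathrm{St}_a,m)$, where $\mathrm{St}_a$ is the Steinberg representation. Let $I$ be an Iwahori subgroup. Then $\pi^I\neq0$. Index the $n$ coordinates by the pairs $(i,j)$ with $i\in\{\frac{1-a}2,\dots,\frac{a-1}2\}$ and $j\in\{\frac{1-m}2,\dots,\frac{m-1}2\}$. The cuspidal support of $\pi$ is the unramified character with exponent $\nu=(i+j)_{i,j}$. We have
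\[
\nu=\frac{a-1}{n-1}\,(mi+j)_{i,j}+\frac{m-1}{n-1}\,(i+aj)_{i,j}.
\]
Both vectors on the right are permutations of the half sum of the positive roots. So for a cocharacter $\lambda$, of length $\ell(\lambda)$ in the extended affine Weyl group,
\begin{equation}\label{slope}
|\langle\nu,\lambda\rangle|\leq\frac{a+m-2}{n-1}\cdot\frac{\ell(\lambda)}2.
\end{equation}
Note that $a+m-2<n-1$, since $a,m\geq2$.

The center of the Iwahori--Hecke algebra over $\Z$ contains the orbit sums $z_\lambda$ of the integral Bernstein basis (\cite{Vi05}). Up to replacing $\nu$ by $-\nu$, the element $z_\lambda$ acts on $\pi^I$ by
\[
\sum_{\lambda'\in S_n\lambda}q^{\ell(\lambda)/2+\langle\nu,\lambda'\rangle}.
\]
By (\ref{slope}), this scalar has positive valuation whenever $\ell(\lambda)>0$.

Choose $y\in\pi^I\cap\Pi^0$ with non-zero image $\bar y$ in $(\Pi^0/\varpi_E)\otimes_k\overline{\mathbb F}_p$. Let $V$ be an irreducible quotient of the subrepresentation generated by $\bar y$. Then $V$ is admissible and $\GK(V)\leq\GK(\Pi)$. The image of $\bar y$ in $V$ is non-zero and is killed by all $z_\lambda$ with $\ell(\lambda)>0$. It thus generates a supersingular module over the pro-$p$ Iwahori--Hecke algebra. By \cite[Thm.~5.3]{OV}, an irreducible admissible representation whose pro-$p$ Iwahori invariants contain such a module is supersingular.
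\end{proof}

By \cite{He}, the representation $V$ is also supercuspidal. We close with the case considered in the introduction.

\begin{example}
Let $F=\Q_p$, $a=m=2$ and $\delta=\mathrm{St}_2$. The completion $\Pi$ has dimension $4$. Since it contains smooth vectors, the roots of $c(u)$ on $\Pi^{\an}$ are $0,-1,-2,-3$. So, with the normalization of \S\ref{setup}, the relation of Thm.~\ref{global} reads
\[
\sum_le_{il}e_{lj}=2e_{ij}\qquad(1\leq i,j\leq4).
\]
Here $\nu=(1,0,0,-1)$. The central elements attached to the three fundamental cocharacters act by
\[
p^{1/2}(p+1)^2,\qquad 2p(p^2+p+1),\qquad p^{1/2}(p+1)^2.
\]
Thus Question~\ref{q}~(1) has a positive answer, and Question~\ref{q}~(2) a negative one. Our argument does not show that $\Pi$ is topologically irreducible, nor that the supersingular representation $V$ has dimension exactly $4$.
\end{example}

\end{document}
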